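\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Central limit theorem for linear eigenvalue statistics of Wigner matrices with H\"older test functions of finite limiting variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the central limit theorem for linear eigenvalue statistics of real symmetric Wigner matrices for every H\"older continuous test function, of arbitrarily small exponent, whose limiting variance is finite. The entries need only $4+\varepsilon$ moments. They may be discrete and need not be identically distributed, and the test function may be rough up to the edges of the spectrum. This establishes Johansson's conjecture for Wigner matrices in the H\"older class. The main tool is a general inequality that bounds expectations of positive spectral functions of a Wigner matrix by $L^2$ norms in the Gaussian orthogonal ensemble.
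\end{abstract}

\section{Introduction}

Let $M=n^{-1/2}W$, where $W=\{w_{jk}\}_{j,k=1}^n$ is a real symmetric matrix whose entries $w_{jk}$, $j\le k$, are independent. Their laws may depend on $j,k,n$, but
\begin{equation}\label{mom2}
\E w_{jk}=0,\qquad \E w_{jk}^2=1\quad(j\ne k),\qquad \E w_{jj}^2=w_2\ge0 .
\end{equation}
With the eigenvalues $\lambda_1,\dots,\lambda_n$ of $M$ and a real test function $\varphi$ we associate
\[
\N_n[\varphi]=\sum_{j=1}^n\varphi(\lambda_j),\qquad
\N_n^*[\varphi]=\N_n[\varphi]-n\int\varphi\rho_{sc},\qquad
\rho_{sc}(x)=\frac{\sqrt{(4-x^2)_+}}{2\pi}.
\]
By Wigner's law, $\N_n^*[\varphi]=o(n)$ in probability for bounded continuous $\varphi$. To describe the fluctuations we assume that for some $\varepsilon_1>0$
\begin{equation}\label{mom4}
\E w_{jk}^4=w_4,\quad \E|w_{jk}|^{4+\varepsilon_1}\le C\quad(j\ne k),\qquad \E|w_{jj}|^{2+\varepsilon_1}\le C .
\end{equation}
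For smooth $\varphi$ the central limit theorem (CLT) \cite{KKP,BY,LP} says that $\N_n^*[\varphi]$ is asymptotically Gaussian, with mean and variance
\begin{align}
m[\varphi]&=\tfrac14\big(\varphi(2)+\varphi(-2)\big)-\tfrac12a_0+(w_2-2)a_2+(w_4-3)a_4,\label{mean}\\
V[\varphi]&=\frac1{2\pi^2}\int_{-2}^2\!\int_{-2}^2\Big(\frac{\varphi(x)-\varphi(y)}{x-y}\Big)^2
\frac{(4-xy)\,dx\,dy}{\sqrt{4-x^2}\sqrt{4-y^2}}+(w_2-2)a_1^2+2(w_4-3)a_2^2\notag\\
&=w_2a_1^2+2(w_4-1)a_2^2+2\sum_{k\ge3}ka_k^2 .\label{var}
\end{align}
Here $a_k=\pi^{-1}\int_0^\pi\varphi(2\cos\theta)\cos k\theta\,d\theta$.

Finiteness of $V[\varphi]$ requires only half a derivative in $L^2$. Johansson \cite[Remark 2.5]{Jo}, working with invariant ensembles, conjectured that finiteness of the limiting variance is all that the CLT needs. For Wigner matrices this has been approached along the scale of Sobolev spaces $H^s$. Shcherbina \cite{Sh} proved the CLT for $s>3/2$ with $4+\varepsilon_1$ moments. Sosoe and Wong \cite{SW} reached $s>1$ for entries with rapidly decaying tails. Landon and Sosoe \cite{LS} reached $s>1/2$ for entries with a smooth sub-Gaussian density and for $\varphi$ supported strictly inside $(-2,2)$. They point out that discrete entries, and the endpoint, appear to be beyond the existing methods. An analogous theorem for Gaussian $\beta$-ensembles is due to Zhang \cite{Zh}. The exact condition was obtained by Kopel \cite{Ko} for the Gaussian unitary ensemble (GUE).

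We obtain the exact condition for all Wigner matrices satisfying (\ref{mom4}) and all H\"older functions.

\begin{theorem}\label{t:1}
Assume (\ref{mom2}) and (\ref{mom4}). Let $\varphi:\R\to\R$ be a Borel function which is H\"older continuous, with some exponent $\alpha>0$, in a neighbourhood of $[-2,2]$. If $V[\varphi]<\infty$, then $\N_n^*[\varphi]$ converges in distribution to the Gaussian law with mean $m[\varphi]$ and variance $V[\varphi]$.
\end{theorem}

Every function of $H^s$ with $s>1/2$ satisfies the hypothesis. So does $\sum_{j\ge1}j^{-1}2^{-j/2}\cos 2^jx$, which on no interval has bounded variation or belongs to such a space. Some continuity has to be assumed: if $w_{jk}=\pm1$, the eigenvalues are algebraic numbers, and changing $\varphi$ on a countable set does not change $V[\varphi]$. We do not determine the weakest admissible modulus of continuity, and we do not treat $\varepsilon_1=0$ or $V[\varphi]=\infty$.

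Fix $0<b\le1/8$, and call $M$ \emph{truncated} if it satisfies (\ref{mom2}) and
\[
|M_{jk}|\le n^{-b}\quad\text{for all }j,k,\qquad \E w_{jk}^4\le C\quad(j\ne k).
\]
We shall deduce the theorem from the following bound for truncated matrices, valid for every $\alpha\in(0,1)$:
\begin{equation}\label{main}
\E\,\N_n^*[\varphi]^2\le C_\alpha\big(\|\varphi\|_{H^{1/2}}+\|\varphi\|_{C^\alpha}\big)^2 .
\end{equation}
Here both norms are the inhomogeneous norms on $\R$. For such $M$ and $\varphi$, the bound also shows that $\N_n[\varphi]$ may be centred by its expectation.

The proof of (\ref{main}) rests on three propositions. The first transfers estimates from the Gaussian orthogonal ensemble (GOE). This is the Gaussian case of (\ref{mom2}) with $w_2=2$, and its expectation is denoted by $\E_\gamma$. Let $F$ be an entire function of a complex symmetric matrix, invariant under orthogonal conjugation. We say that $F$ has \emph{type $T$} if
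\[
|F(Z)|\le\|F\|\exp\big\{nT\max_j|\Im\lambda_j(Z)|\big\}
\]
with a finite constant $\|F\|$. For $\xi$ in the square $\Xi=[-2\sqrt n,2\sqrt n]^2$ put
\[
F_\xi(M)=F(\xi_1/n+\sigma M),\qquad \sigma=(1+\xi_2/n)^{1/2}.
\]

\begin{proposition}\label{p:comp}
Let $M$ be truncated, $\delta=b^2/300$ and $1\le T\le n^\delta$. If $F$ has type $T$ and is nonnegative on real matrices, then for every $K>2$
\[
\E F(M)\le C_KT^2\int_\Xi\frac{(\E_\gamma F_\xi^2)^{1/2}}{(1+|\xi|)^K}\,d\xi+C_Kn^{2-K/2}\|F\| .
\]
\end{proposition}

Functions of type $T=1$ resolve individual eigenvalues, and for them only a constant factor is lost. This is what allows us to reach the endpoint. The Gaussian estimate to be transferred is the following.

\begin{proposition}\label{p:goe}
For $\alpha\in(0,1)$ put $[\varphi]_\alpha=\|\varphi\|_{C^\alpha}+\min\{\|\varphi\|_{H^{1/2}},\sqrt n\|\varphi\|_{L^2}\}$. Then $\E_\gamma|\N_n^*[\varphi]|^p\le C_{p,\alpha}[\varphi]_\alpha^p$ for every $p\ge1$.
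\end{proposition}

The third proposition disposes of scales well below the level spacing, where \cite{LS} relies on the density of the entries.

\begin{proposition}\label{p:high}
Let $M$ be truncated, $0<\epsilon\le10^{-3}$ and $t\ge n^{1+5\epsilon}$. If $\widehat\varphi$ is supported in $\{t/2\le|\tau|\le2t\}$, then
\[
\E\,\N_n[\varphi]^2\le n^{-\epsilon}(\log n)^C\,t\|\varphi\|_{L^2}^2 .
\]
\end{proposition}

Several ideas come from earlier work. Extending the CLT by means of an a priori bound is the scheme of \cite{Sh}. The Littlewood--Paley decomposition was brought to this problem in \cite{SW}, and decay of characteristic functions was used at high frequencies in \cite{LS}. Proposition \ref{p:comp} combines an iterated Lindeberg replacement with the low-degree likelihood ratio \cite{KWB}, averaged over the orthogonal group; see \cite{KMW,CL} for related uses of this ratio. Proposition \ref{p:goe} starts from the superposition identity of Forrester and Rains \cite{FR}. Proposition \ref{p:high} uses a net argument in the manner of \cite{RV,Ve} and Weyl differencing, which was applied to symmetric random matrices in \cite{CTV}.

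\section{Proofs}

Throughout, $n$ is large and $C,c>0$ do not depend on $n$. We write $A\prec B$, or $B\succ A$, if $A\le B(\log n)^C$. A quantity is \emph{negligible} if it is $O(\exp(-n^c))$. We denote by $\|\cdot\|$ the operator norm, by $|\cdot|$ the Euclidean norm, and by $G(z)$ the resolvent $(M-z)^{-1}$. Pairs $e=(i,j)$ with $i\le j$ are called edges, or loops if $i=j$. The symmetric matrices $E_e$ with entries $0,1$ are defined by $M=\sum_eM_eE_e$.

Let a symmetric matrix $X$ have independent centred entries bounded by $a$, and let the variances in each row sum to at most $v^2$. Then \cite[Corollary 3.12, Remark 3.13]{BvH}
\begin{equation}\label{norm}
\Prob\{\|X\|>3v+u\}\le ne^{-cu^2/a^2}.
\end{equation}
In particular, a truncated matrix has $\|M\|\le4$ with probability at least $1-\exp(-cn^{2b})$.

\begin{lemma}\label{l:trunc}
Under (\ref{mom2}) and (\ref{mom4}), if $b$ is small enough, then $M$ coincides with a truncated matrix with probability $1-o(1)$.
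\end{lemma}

\textit{Proof.} Let $q=n^{1/2-b}$ and let $w$ be an entry. Put $k=4+\varepsilon_1$ off the diagonal and $k=2+\varepsilon_1$ on it. Set $\widetilde w=w\mathbf 1_{|w|\le q}$, $\mu=\E\widetilde w$ and $d=\E w^2-\E\widetilde w^2$. Then $d\le Cq^{2-k}$ and $\mu^2\le Cq^{-k}d$. With probability $p=C'q^{-k}$, replace $\widetilde w$ by an independent variable with values $\pm(\E w^2+(1-p)d/p)^{1/2}$ and mean $-(1-p)\mu/p$. For large $C'$ this variable exists and is bounded by $q$. The mean and variance of $w$ are thereby restored, and off the diagonal the fourth moment stays bounded. The probability that some entry changes is $O(n^2q^{-4-\varepsilon_1}+nq^{-2-\varepsilon_1})=o(1)$. $\square$

\medskip
For a Gaussian entry the same construction works with $p=e^{-q}$. The next lemma bounds the principal submatrices $G_{SS}$ of the resolvent by the usual induction on scales (cf.\ \cite{CMS}). We shall need the stated probability.

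\begin{lemma}\label{l:res}
Let each of the independent entries of $M$ be distributed either as in a truncated matrix or as in the GOE. Let $2\le s\le n^{b/4}$ and $\eta_s=s\log^4n/n$. With probability at least $1-\exp(-s\log^2n)$,
\[
\|G_{SS}(z)\|\le C\max\{1,\eta_s/|\Im z|\}\qquad\text{for all }|S|\le s,\ z\notin\R .
\]
\end{lemma}

\textit{Proof.} We may assume that all entries are bounded by $n^{-b}$, and we work on the event $\|M\|\le4$. Write $z=x+i\eta$ with $\eta>0$. Since $\|(G^2)_{SS}\|\le\|(GG^*)_{SS}\|\le\|G_{SS}\|/\eta$, the function $\eta\|G_{SS}(x+i\eta)\|$ is nondecreasing in $\eta$. So it suffices to treat $\eta\ge\eta_s$.

Let $G^J$ be the resolvent of $M$ with the rows and columns in $J$ removed, and let $l_0=\lceil\log_2n\rceil$. We prove by induction on $l\le l_0$ that $\|G^J_{SS}(z)\|\le20$ for $\eta\ge\max\{2^{-l},\eta_s\}$ and all disjoint $J,S$ with $|J|\le s(l_0-l)$, $|S|\le s$. This is trivial if $\eta\ge1$ or $|x|\ge5$, so let $|z|\le6$. By the previous step and monotonicity, the entries of $G^J$ and of $R=G^{J\cup S}$ are bounded by $40$. Schur's formula reads
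\[
(G^J_{SS})^{-1}=M_{SS}-z-B^TRB,
\]
where the block $B$ is independent of $R$. For a real unit vector $v$, the coordinates of $y=Bv$ are independent, centred, of variance $1/n$, and bounded by $a=\sqrt s\,n^{-b}$.

Fix a small $\theta>0$ and an $R$ with entries bounded by $40$. By the decoupled inequality of \cite[Theorem 3.3]{GLZ}, the off-diagonal part of $y^TRy$ exceeds $\theta$ in modulus with probability at most
\[
C\exp\Big(-c_\theta\min\Big\{\frac{n^2}{\|R\|_{\HS}^2},\ \frac n{\|R\|},\
\Big(\frac{n}{a^2\max_i(RR^*)_{ii}}\Big)^{1/3},\ \frac1{a\max_{ij}|R_{ij}|^{1/2}}\Big\}\Big).
\]
As $(RR^*)_{ii}=\Im R_{ii}/\eta$, this is at most $\exp(-cs\log^4n)$. Bernstein's inequality gives the same bound for the deviation of the diagonal part from $n^{-1}\Tr R$. Take a union bound over $l,J,S$, a $1/4$-net of vectors $v$, and an $n^{-3}$-grid of points $z$. These are $\exp(O(s\log^2n))$ events.

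Moreover, $\|M_{SS}\|\le sn^{-b}$, and by interlacing $n^{-1}\Tr R=g+o(1)$, where $g=n^{-1}\Tr G^J$. Hence on the grid
\[
\|(G_{SS}^J)^{-1}+z+g\|\le C\theta .
\]
Averaging over singletons $S$ gives $g(z+g)=-1+O(\theta)$, so $|z+g|\ge1/13$. Thus $\|G^J_{SS}\|\le14$ on the grid, and continuity in $z$ completes the step. $\square$

\medskip
We now prepare the proof of Proposition \ref{p:comp}. From here on $M$ is truncated, and $D=\lfloor n^{b^2/40}\rfloor$. For a symmetric matrix $X$ put $x_e=\Tr XE_e$. If $P$ is a polynomial in $X$, then $P(\partial)$ is obtained by replacing $x_e$ with $\partial_e=\partial/\partial M_e$. The part of degree $d$ of a power series $P$ is denoted by $P_d$, and the part of degree at most $D$ by $P_{\le D}$. Consider
\[
\mathcal L(X)=\frac{\E e^{\Tr XM}}{\E_\gamma e^{\Tr XM}}=\prod_e\mathcal L_e(x_e),\qquad \mathcal L_e(x)=\sum_kc_{e,k}x^k .
\]
If $\Gamma$ is an independent GOE matrix, then $k!c_{e,k}=\E(M_e+i\Gamma_e)^k$. Hence
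\begin{equation}\label{ck}
k!\,|c_{e,k}|\le C^k\omega_e(k),\qquad k\le D .
\end{equation}
Here $\omega_e(0)=1$ and $\omega_e(1)=0$. For loops, $\omega_e(k)=n^{-1-b(k-2)}$ if $k\ge2$. For the other edges,
\[
\omega_e(2)=0,\qquad\omega_e(3)=n^{-3/2},\qquad\omega_e(k)=n^{-2-b(k-4)}\quad(k\ge4).
\]
We view a multi-index $\nu=(\nu_e)$ as a multigraph without isolated vertices, of degree $|\nu|=\sum\nu_e$ and weight $\omega(\nu)=\prod\omega_e(\nu_e)$.

\begin{lemma}\label{l:count}
Call exceptional the following connected multigraphs: a triple edge, a quadruple edge, a double loop, and a path of two triple edges. Those of the last three kinds have total weight $O(1)$. The non-exceptional connected multigraphs of degree $d$ have total weight at most $(4d^2n^{-b^2/2})^d$.
\end{lemma}

\textit{Proof.} There are at most $(2d)^{2d}$ shapes of degree $d$. Consider a connected shape of nonzero weight with $l$ distinct loops and $m$ other distinct edges, $m_3$ of which are triple. Let $u$ be the total multiplicity in excess of $2$ on loops and of $4$ on the other edges. The shape has at most $m+1$ vertices, so its copies have total weight at most $n^\rho$, where
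\[
\rho=1-m+m_3/2-l-bu .
\]
Since $d\le4m+2l+u$ and $b\le1/8$, we have $\rho\le1-bd$. By inspection, $\rho=1/2$ for a triple edge, $\rho=0$ for the other exceptional shapes, and $\rho\le-b$ in all remaining cases. Finally, $\min\{-b,1-bd\}\le-b^2d/2$. $\square$

\begin{lemma}\label{l:exp}
If $F$ has type $T$ with $1\le T\le D^{1/7}$, then
\[
|\E F(M)-\E_\gamma\mathcal L_{\le D}(\partial)F|\le e^{-D}\|F\| .
\]
\end{lemma}

\textit{Proof.} Order the edges lexicographically. Let $\E^e$ integrate all entries except $M_e$, with the GOE law before $e$ and the given law after $e$. For a function $g$ of $M_e$ put
\[
\mathcal R_{e,k}g=\E g-\sum_{j\le k}c_{e,j}\E_\gamma g^{(j)} .
\]
Replacing the entries one at a time, we write the difference to be estimated as
\begin{equation}\label{tele}
\sum_e\sum_\nu\Big(\prod_{e'}c_{e',\nu_{e'}}\Big)\,\E^e\mathcal R_{e,D-|\nu|}\,\partial^\nu F .
\end{equation}
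Here $\nu$ runs over the multi-indices supported before $e$ with $|\nu|\le D$.

Let $e=(i_0,j_0)$. Suppose that a component of $\nu$ is a triple edge $(i,j)$ with $i<j$ and $i<i_0$. Then the whole row $i$ is Gaussian. Changing the signs of row and column $i$ preserves $\E^e$ and $M_e$ and reverses the sign of $\partial^\nu F$, so the term vanishes. In the remaining terms at most one component is a triple edge, and it contains the vertex $i_0$.

The functional $\mathcal R_{e,k}$ annihilates polynomials of degree at most $k$. Taylor's formula and (\ref{ck}) therefore give
\[
|\mathcal R_{e,k}g|\le\frac{(Cn^{-b})^{k+1}}{(k+1)!}\sup_{|x|\le n^{-b}}|g^{(k+1)}(x)|+e^{-\sqrt n}\sup_{x\in\R}|g^{(k+1)}(x)| .
\]
By Cauchy's estimate, the derivatives of $F$ of order at most $D+1$ are bounded by $n^{CD}\|F\|$ on real matrices, and (\ref{tele}) has at most $n^{CD}$ terms. So we may drop the last term above. We may also discard the exceptional event of Lemma \ref{l:res}, applied with $s=2D+2$ to the hybrid matrix $X$ whose entry at $e$ has the given law.

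Let $S$ consist of the vertices of $\nu$ and $e$. For $|\Im z|\ge D/(nT)$ we now have $\|G_{SS}(z)\|\le\Lambda/4$, where $\Lambda=CT\log^4n$. If a complex $Z$ is supported on $S\times S$ and $\|Z\|\le3/\Lambda$, then $X+Z$ has no eigenvalue in this region. Hence $|F(X+Z)|\le e^D\|F\|$.

Apply Cauchy's estimate with radius $1/\Lambda$ in $M_e$, and with radius $1/(d\Lambda)$ in the entries of each component of degree $d$. If the components of $\nu$ have degrees $d_1,d_2,\dots$ and $k=D-|\nu|$, we get
\[
\sup_{|M_e|\le n^{-b}}|\partial_e^{k+1}\partial^\nu F|\le e^D\|F\|\,(k+1)!\,\nu!\,\Lambda^{D+1}\prod_rd_r^{d_r}.
\]
Put $x=D^{1/6}\le n^b$. What remains of (\ref{tele}) is at most
\[
n^2\|F\|\,(C\Lambda/x)^{D+1}\max_e\sum_\nu\omega(\nu)\prod_r(d_rx)^{d_r}.
\]
By Lemma \ref{l:count}, the sum over the surviving $\nu$ is at most
\[
(1+Cx^3n^{-1/2})\exp\Big\{Cx^6+\sum_{d\le D}(4d^3xn^{-b^2/2})^d\Big\}\le e^{CD}.
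\]
Since $\Lambda/x\to0$, the lemma follows. $\square$

\medskip
We equip polynomials with the Fock norm $\|P\|_\F^2=\E|P(X)|^2$, where $X=n(\Gamma+i\Gamma')/\sqrt8$ and $\Gamma,\Gamma'$ are independent GOE matrices. We use three standard properties of Wick products \cite{Ja}.
\begin{itemize}
\item[(F1)] $|\E_\gamma P(\partial)F|\le\|P\|_\F(\E_\gamma|F|^2)^{1/2}$, by Gaussian integration by parts.
\item[(F2)] For real symmetric $A_r,B_s$, the scalar product of $\prod_{r\le d}\Tr XA_r$ and $\prod_{s\le d}\Tr XB_s$ is the permanent of the matrix $(\frac n2\Tr A_rB_s)$.
\item[(F3)] $\|PP'\|_\F\le2^{(d+d')/2}\|P\|_\F\|P'\|_\F$ for homogeneous $P,P'$ of degrees $d,d'$.
\end{itemize}
Let $\overline P(X)$ be the average of $P(OXO^T)$ over Haar distributed orthogonal matrices $O$. For invariant $F$ we have $\E_\gamma P(\partial)F=\E_\gamma\overline P(\partial)F$. Put $p_k=n^{-k}\Tr X^k$.

\begin{lemma}\label{l:haar}
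As a formal power series, $\overline{\mathcal L}=\exp(A_1p_1^2+A_2p_2^2)\,\mathcal Q$, where $|A_1|,|A_2|\le C$ and $\sum_{d\le D}\|\mathcal Q_d\|_\F\le C$.
\end{lemma}

\textit{Proof.} Let $u,v$ be independent uniform unit vectors. For a loop put $k_e=2$, and for the other edges put $k_e=4$. Define, respectively,
\[
\pi_e=\E(u^TXu)^2=\frac{(\Tr X)^2+2\Tr X^2}{n(n+2)},\qquad
\pi_e=\E(2u^TXv)^4=48\,\frac{(\Tr X^2)^2+2\Tr X^4}{n^2(n+2)^2}.
\]
Set $Q^e=\mathcal L_e(x_e)\exp(-c_{e,k_e}\pi_e)$ and $Q=\prod_eQ^e$. By (\ref{ck}),
\begin{equation}\label{fact}
\overline{\mathcal L}=\exp(A_1p_1^2+A_2p_2^2+A_3p_2+A_4p_4)\,\overline Q,\qquad|A_i|\le C .
\end{equation}
The part $Q^e_k$ is a combination of the products $x_e^{k-jk_e}\pi_e^j$, with coefficients of total size at most $C^k\omega_e(k)$. In particular $Q^e_{k_e}=c_{e,k_e}(x_e^{k_e}-\pi_e)$.

Let $|\nu|=d\le D$ and $Q^\nu=\prod_eQ^e_{\nu_e}$. If $\nu$ has a vertex of odd degree, then $\overline{Q^\nu}=0$, by a change of sign at that vertex. Suppose that $l$ components of $\nu$ are quadruple edges or double loops. We claim that
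\begin{equation}\label{gain}
\|\overline{Q^\nu}\|_\F\le(Cd^7)^d\,\omega(\nu)\,n^{-l/4}.
\end{equation}

Consider a product $\Phi$ of $d$ factors of the form $u_i^TXu_j$, where $u_1,\dots,u_{2d}\in\R^n$. If all $|u_i|\le2$, then (F2) gives
\[
\|\overline\Phi\|_\F^2\le d!\,n^d\,\E_O\max_{i,j}|u_i^TOu_j|^{2d}\le(Cd)^{2d}.
\]
The average $\overline\Phi$ is unchanged by a simultaneous orthogonal transformation of the $u_i$. By the first fundamental theorem of invariant theory, it is a polynomial of degree at most $d$ in the variables $h_{ij}=u_i^Tu_j-\delta_{ij}$, with coefficients in the Fock space. The bound just obtained holds on the cube $|h_{ij}|\le1/(2d)$, every point of which comes from a Gram matrix. By Markov's inequality for derivatives of polynomials, each coefficient has norm at most $(Cd)^d(2d^3)^d$. There are at most $(5d^2)^d$ coefficients.

Now $Q^\nu$ is a combination of expectations of such products. Each vertex of $\nu$ is represented by its coordinate vector, and each factor $\pi_e$ by new uniform unit vectors. Each of the $l$ distinguished components contributes a difference $x_e^{k_e}-\pi_e$, whose two terms differ only in the choice of that component's vectors. These differences cancel every monomial in $h$ that fails to involve all $l$ components. A surviving monomial has degree at least $l/2$, so by H\"older's inequality its expectation is at most $(Cd/n)^{l/4}$ in modulus. This proves (\ref{gain}).

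Triple edges and paths of two triple edges have vertices of odd degree. Hence (\ref{gain}) and Lemma \ref{l:count} yield
\[
\|\overline Q_d\|_\F\le(Cd^9n^{-b^2/2})^d\le n^{-b^2d/4},\qquad1\le d\le D .
\]
For $k=2,4$, the variable $p_k(X)=8^{-k/2}\Tr(\Gamma+i\Gamma')^k$ is centred. Its gradient in the underlying standard Gaussian variables is at most $C\|\Gamma+i\Gamma'\|^{k-1}$. The Gaussian inequality $\|f-\E f\|_q\le C\sqrt q\,\|\nabla f\|_q$ then gives $\|p_k^j\|_\F\le(Cj)^{j/2}$ for $j\le D$. By (F3) and (\ref{fact}), the series $\mathcal Q=\exp(A_3p_2+A_4p_4)\overline Q$ has the required property. $\square$

\medskip
The factor $\exp(A_1p_1^2+A_2p_2^2)$ need not have bounded norm, because $\Tr M$ or $\Tr M^2$ may be deterministic. Averaging over $\xi$ removes this difficulty.

\medskip
\textit{Proof of Proposition \ref{p:comp}.} The Laplace transform of $\xi_1/n+\sigma\Gamma$ is that of $\Gamma$ multiplied by $\exp(\xi_1p_1+\xi_2p_2)$. So under the expectation with respect to this matrix, $p_1(\partial)$ and $p_2(\partial)$ act as $\partial_{\xi_1}$ and $\partial_{\xi_2}$. Put $\Psi_d(\xi)=\E_\gamma(\mathcal Q_d(\partial)F)_\xi$. By (F1),
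\begin{equation}\label{Psi}
|\Psi_d(\xi)|\le2\|\mathcal Q_d\|_\F(\E_\gamma F_\xi^2)^{1/2},\qquad\xi\in\Xi,\ d\le D .
\end{equation}
The function $F_\xi$ has type $2T\le D^{1/7}$. Lemmas \ref{l:exp} and \ref{l:haar} give
\begin{equation}\label{series}
\E F_\xi(M)=\sum_{m=2j+4k+d\le D}\frac{A_1^jA_2^k}{j!\,k!}\,\sigma^m\,
\partial_{\xi_1}^{2j}\partial_{\xi_2}^{2k}\Psi_d(\xi)+O(e^{-D}\|F\|).
\end{equation}
For a large constant $A$ introduce the weight
\[
\zeta(\xi)=\int_{|\xi'|\le\sqrt n}(1+|\xi'|)^{-K}e^{-|\xi-\xi'|^2/A}\,d\xi' .
\]
Cauchy's estimate with radii $\sqrt{Aj}$ and $\sqrt{Ak}$ shows that on $\Xi$
\[
|\partial_{\xi_1}^{2j}\partial_{\xi_2}^{2k}(\sigma^m\zeta)|\le C_{A,K}\,j!\,k!\,(C/A)^{j+k}(1+|\xi|)^{-K},
\]
with $C$ independent of $A$. Integrate (\ref{series}) against $\zeta$ over $\Xi$, and integrate by parts. The boundary terms are $O(n^{CD}e^{-cn}\|F\|)$, and for large $A$ the series in $j,k$ converges geometrically. Since $F\ge0$ and $\zeta\ge c(1+|\xi|)^{-K}$ for $|\xi|\le\sqrt n$, we obtain from (\ref{Psi})
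\begin{equation}\label{avg}
\int_{|\xi|\le\sqrt n}\frac{\E F_\xi(M)}{(1+|\xi|)^K}\,d\xi\le
C\int_\Xi\frac{(\E_\gamma F_\xi^2)^{1/2}}{(1+|\xi|)^K}\,d\xi+Ce^{-D}\|F\| .
\end{equation}

If $\|M\|\le4$, the function $g(y)=F(y_1/n+(1+y_2/n)M)$ is bounded on $\R^2$ and has exponential type at most $4T$ in each variable. Hence $g(0)=T^2\int g(y)k(Ty)\,dy$ for a fixed Schwartz function $k$. It follows that
\[
F(M)\le CT^2\int_{|y|\le\sqrt n/4}\frac{g(y)\,dy}{(1+|y|)^K}+CT^2n^{1-K/2}\|F\| .
\]
Substitute $\xi_1=y_1$ and $\xi_2=2y_2+y_2^2/n$, take expectations, and use (\ref{avg}) and (\ref{norm}). $\square$

\medskip
\textit{Proof of Proposition \ref{p:goe}.} We may assume that $\alpha\le1/4$ and that $[\varphi]_\alpha$ is a small constant. Let $\psi_k$ be the orthonormal Hermite functions, scaled so that $\psi_ke^{nx^2/4}$ is a polynomial. Then
\begin{equation}\label{ladder}
\psi_k'=\tfrac12\sqrt n\,\big(\sqrt k\,\psi_{k-1}-\sqrt{k+1}\,\psi_{k+1}\big).
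\end{equation}
Let $\Pi_k$ be the orthogonal projection onto $\mathcal P_k=\mathrm{span}\{\psi_j:j<k\}$. Put $\kappa(x)=|4-x^2|+n^{-2/3}$ and $\chi(x)=\exp\{-cn(|x|-2)_+^{3/2}\}$. For $|k-n|\le2$ we have
\begin{equation}\label{herm}
\begin{gathered}
|\psi_k|\le C\kappa^{-1/4}\chi,\qquad|\psi_k'|\le Cn\kappa^{1/4}\chi,\\
n\Big|\int_0^x\psi_k\Big|\le C\kappa(\min\{|x|,2\})^{-3/4},\qquad
|\Pi_k(x,x)-n\rho_{sc}(x)|\le C\chi/\kappa .
\end{gathered}
\end{equation}
The first two bounds are classical \cite{AW}. The third follows from them by integrating by parts in the equation $4\psi_k''=n^2(x^2-(4k+2)/n)\psi_k$. The fourth is proved in \cite{GT} for $|x|\le2-Cn^{-2/3}$, and elsewhere it follows from $\frac d{dx}\Pi_k(x,x)=-\sqrt{nk}\,\psi_k\psi_{k-1}$. We also use the theorem of Askey and Wainger \cite{AW}: the $\Pi_k$ are uniformly bounded on $L^q(\R)$ for $4/3<q<4$.

Consider first the GUE with kernel $\Pi_k$. Its linear statistic has variance
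\[
v=\tfrac12\iint(\varphi(x)-\varphi(y))^2\,\Pi_k(x,y)^2\,dx\,dy\le\int\varphi(x)^2\Pi_k(x,x)\,dx\le Cn\|\varphi\|_{L^2}^2 .
\]
The Christoffel--Darboux formula can be written as
\[
\Pi_k(x,y)=\frac{\psi_k(x)\psi_k'(y)-\psi_k'(x)\psi_k(y)}{n(x-y)}-\frac12\psi_k(x)\psi_k(y).
\]
Together with (\ref{herm}), it gives
\[
v\le C\|\varphi\|_\infty^2+C\iint\Big(\frac{\varphi(x)-\varphi(y)}{x-y}\Big)^2\sqrt{\frac{\kappa(y)}{\kappa(x)}}\,\chi(x)\chi(y)\,dx\,dy .
\]
The region $\kappa(y)\le2\kappa(x)$ contributes at most $C\|\varphi\|_{H^{1/2}}^2$. In its complement $|x-y|\ge c\min\{\kappa(y),1\}$, and the contribution is at most $C\|\varphi\|_{C^\alpha}^2\int_{-3}^3\kappa^{2\alpha-1}$. Thus $v\le C[\varphi]_\alpha^2$.

Subtract from $\varphi$ its linear interpolant at $\pm2$, multiplied by a fixed smooth cutoff equal to $1$ on $[-4,4]$. This preserves the bounds on $v$ and $\|\varphi\|_{C^\alpha}$. Outside an event of negligible probability, it changes $\N_n^*$ by a bounded multiple of the Gaussian variable $\Tr M$. So we may assume that
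\begin{equation}\label{vanish}
|\varphi|\le C[\varphi]_\alpha\min\{\kappa,1\}^\alpha .
\end{equation}
For any point configuration write $\N^*=\sum\varphi(x_i)-n\int\varphi\rho_{sc}$. For the GUE, (\ref{herm}) and (\ref{vanish}) give $|\E\N^*|\le C$. By \cite[Theorem 3.1]{BD},
\[
\Prob\{|\N^*-\E\N^*|\ge u\}\le2\exp\big(-c\min\{u^2/v,\,u/\|\varphi\|_\infty\}\big).
\]
Therefore
\begin{equation}\label{gue}
\E_{\rm GUE}\,e^{\pm2\N^*}\le C .
\end{equation}

Let $N$ be the even one of $n-1$ and $n$. Superimpose two independent orthogonal ensembles with weight $e^{-nx^2/4}$ and sizes $N$ and $N+1$. One of them is our GOE. By \cite[(4.6)]{FR}, the density of the $2N+1$ ordered points is proportional to $\prod e^{-nx_i^2/4}$ times the product of two Vandermonde determinants, one of the $N$ even-numbered points and one of the $N+1$ odd-numbered points. The even points form the GUE with kernel $\Pi_N$ \cite[Theorem 4.3]{FR}. Integrating them out shows that the odd points have density proportional to
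\[
\det[\psi_j(x_i)]_{i,j=0}^N\;\det[q_j(x_i)]_{i,j=0}^N ,
\]
where $q_0,\dots,q_N$ is any basis of the space $\{q:q'\in\mathcal P_N\}$.

For $k=N-1,N$, let $g_k$ be the primitive of $\frac12\sqrt{n(k+1)}\,\psi_{k+1}$ that is orthogonal to $\psi_0$. For $k\le N-2$ put $g_k=0$. By (\ref{ladder}) we can take $q_k=\psi_k+g_k$. The space $\mathcal P_{N+1}$ is spanned by $\psi_0$ and the derivatives of elements of $\mathcal P_N$, so $g_k\perp\mathcal P_{N+1}$. The third bound in (\ref{herm}) and $g_k\perp\psi_0$ give $|g_k(0)|\le C$, and hence $|g_k(x)|\le C\kappa(\min\{|x|,2\})^{-3/4}$.

Put $f=e^{\pm2\varphi}-1$, $\Pi=\Pi_{N+1}$ and $h_j=(1+\Pi f\Pi)^{-1}\psi_j\in\mathcal P_{N+1}$. Andr\'eief's identity gives
\[
\E\prod_{\rm odd}(1+f(x_i))=\det(1+\Pi f\Pi)\,\det\Big[\delta_{jk}+\int fh_jg_k\Big]_{j,k\in\{N-1,N\}} .
\]
The first factor is the same expectation for the GUE. We show that the second is bounded. Choose $q<4$ so close to $4$ that its conjugate exponent satisfies $1/q'>3/4-\alpha$. Then $\|\psi_j\|_q\le C$, and since $\|f\|_\infty$ is small, the Askey--Wainger theorem gives $\|h_j\|_q\le C$. By (\ref{vanish}), $fg_k$ is bounded in $L^{q'}$ on $|x|\le2+n^{-2/3}\log n$. Outside this interval we have $|h_j(x)|\le2\Pi(x,x)^{1/2}$ and $|g_k|\le C\sqrt n$, so the contribution is $o(1)$.

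Thus (\ref{gue}) holds for the odd points as well as for the even ones. By the Schwarz inequality, the statistics $\N',\N''$ of the two orthogonal ensembles, centred as above, satisfy $\E e^{\pm(\N'+\N'')}\le C$. The ensemble of even size $N$ has one-point function $\Pi_N(x,x)+\psi_{N-1}(x)g_{N-1}(x)$ \cite{TW}. So $|\E\N'|\le C$ by (\ref{herm}) and (\ref{vanish}), and then $|\E\N''|\le C$ by Jensen's inequality. Independence and Jensen's inequality now give $\E e^{\pm\N'}+\E e^{\pm\N''}\le C$. $\square$

\medskip
We turn to Proposition \ref{p:high}. Choose $C_1$ so large that every off-diagonal entry satisfies $|w_e|\le C_1$ with probability at least $0.95$, and has conditional variance at least $1/2$ on this event. Let $\phi_e$ be the characteristic function of this conditional law, and put
\[
d_e(\theta)=(1-|\phi_e(\theta)|^2)^{1/2}=\big(2\E\sin^2(\theta(w'-w'')/2)\big)^{1/2},
\]
where $w',w''$ are independent with this law. The function $d_e$ is even and subadditive, and $d_e(\theta)\ge c|\theta|$ for $|\theta|\le c$. We first show that sums of two approximate eigenvectors have no arithmetic structure.

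\begin{lemma}\label{l:net}
Fix $0<\epsilon<1/4$. Outside an event of negligible probability, the following holds for all $j$, all $x_1,x_2\in[-5,5]$ and all $y_1,y_2\in\R^n$. If $y=y_1+y_2$ has $|y|\ge\sqrt n$ and
\[
\|y_k\|_\infty+|(M-x_k)y_k|\le n^{1/2-\epsilon},\qquad k=1,2,
\]
then $d_{ij}(y(i))<n^{-\epsilon/2}$ for at most $n/10$ indices $i\ne j$.
\end{lemma}

\textit{Proof.} Put $\varrho=n^{-\epsilon/2}$. In any interval of length $c$, the set $\{d_{ij}<\varrho\}$ has diameter at most $C\varrho$. So rounding this set to $\varrho\mathbb Z$ gives at most $C$ points per unit interval.

Suppose that $\|M\|\le4$ and that the assertion fails for $y_1,y_2$. Round $y$ to $\hat y\in(\varrho\mathbb Z)^n$, and write $y_1=a\hat y+y'$ with $y'\perp\hat y$. Round $y'$ to $\hat y'\in(\varrho\mathbb Z)^n$, and round $a,x_k$ to $\hat a,\hat x_k\in n^{-2}\mathbb Z$. The vectors $\hat y_1=\hat a\hat y+\hat y'$ and $\hat y_2=\hat y-\hat y_1$ satisfy $\|\hat y_k-y_k\|_\infty\le C\varrho$. Hence
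\begin{equation}\label{netev}
|(M-\hat x_k)\hat y_k|\le C\varrho\sqrt n,\qquad k=1,2 .
\end{equation}
Fix the dyadic orders $\sigma_1$ of $|\hat y|/\sqrt n$ and $\sigma_2$ of $\max\{\varrho,|y'|/\sqrt n\}$. Put $U=\sigma_1\sigma_2/\varrho^2\le n$. The vector $\hat y$ lies in one of $(C\sigma_1)^n$ unit cubes, with at most $C^n\varrho^{-0.9n}$ choices in each. There are at most $(C\sigma_2/\varrho)^n$ choices of $\hat y'$. So the rounded data take at most $(CU)^n\varrho^{n/10}$ values.

Fix one such value, and put $v_l=(\hat y_1(l),\hat y_2(l))/(\varrho\sqrt n)\in\R^2$. Then $\max|v_l|=o(1)$ and
\[
\det\Big(1+\sum_lv_lv_l^T\Big)=1+\sum_l|v_l|^2+\sum_{l<l'}|v_l\wedge v_{l'}|^2\ge cU^2 .
\]
Let $\theta=\epsilon/100$. Averaging over subsets, we find a set $J$ of size $\lfloor\theta n\rfloor$ for which the same bound holds, with a smaller $c$, when $l$ is restricted to $J$. For $i\notin J$, Esseen's inequality bounds the probability that $\sum_{l\in J}w_{il}v_l$ lies in a given unit disc by
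\[
C\int_{|s|\le1}\prod_{l\in J}|\E e^{iw_{il}\,s\cdot v_l}|\,ds\le C\int_{\R^2}e^{-\sum_{l\in J}(s\cdot v_l)^2/4}\,ds\le C/U .
\]
Given the other entries of $W$, these sums are independent for different $i\notin J$. By Chebyshev's inequality, (\ref{netev}) forces at least $(1-2\theta)n$ of them into prescribed discs of radius $C/\sqrt\theta$. So (\ref{netev}) has probability at most $C^nU^{-(1-2\theta)n}$. The union bound gives $C^n\varrho^{n/10}n^{2\theta n}\le e^{-n}$. $\square$

\medskip
Fix $0<\epsilon\le10^{-3}$. Let $\mathcal E_\pm$ be the set of off-diagonal edges $e=(i,j)$ with $|w_e|\le C_1$ and $(-1)^{i+j}=\pm1$. Given $1\le L\le n^{1-\epsilon}$, resample each entry in $\mathcal E_+\cup\mathcal E_-$ from its conditional law, independently with probability $L/n^2$. The resulting matrix
\[
M'=M+\Delta_++\Delta_- ,
\]
with $\Delta_\pm$ supported on $\mathcal E_\pm$, has the same law as $M$. We write $\E'$ for the expectation over the resampling, given $M$.

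Let $\Omega$ be the event that
\begin{itemize}
\item Lemma \ref{l:res} holds with $s=2$, and Lemma \ref{l:net} holds with $\epsilon/4$ in place of $\epsilon$;
\item each column of $W$ has at least $0.9n$ entries bounded by $C_1$;
\item $\|M\|\le4$ and $\|\E'\Delta_\pm\|\le CL/n^2$.
\end{itemize}
The last bound is an instance of (\ref{norm}) and does not depend on $L$. The complement of $\Omega$ has probability smaller than any power of $n$. Until the end of Lemma \ref{l:cluster} we fix $M\in\Omega$.

By Lemma \ref{l:res}, the spectral measure of each coordinate vector gives mass $\prec1/n$ to any interval of length $1/n$. For $|x|\le5$ define
\[
\G_x=(|M-x|+1/n)^{-1},\qquad\|\Delta\|_x=\|\G_x^{1/2}\Delta\G_x^{1/2}\|_{\HS}.
\]
Then $(\G_x)_{ii}\prec1$ and $\|\G_x\|_{\HS}\prec n$. Consequently $\|E_e\|_x\prec1$ and $\|\E'\Delta_\pm\|_x\prec L/n$. Let $\Delta^\circ$ be the centred contribution of any set of edges to $\Delta_++\Delta_-$. It is a sum of independent terms of norm $\prec n^{-1/2}$ and of total variance $\prec L/n$. By Bernstein's inequality in Hilbert space \cite{Pi}, outside an event of negligible probability,
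\begin{equation}\label{small}
\|\Delta^\circ\|_x\le n^{\epsilon/10}\sqrt{L/n}.
\end{equation}

Call a function of $\Delta$ \emph{regular at $x$ with bound $B$} if it is holomorphic and bounded by $B$ on a ball $\|\Delta\|_x\le(\log n)^{-C}$ of complex symmetric matrices. By (\ref{small}), our perturbations lie well inside such balls outside an event of negligible probability. We omit this event from expectations of regular functions. Gradients are taken with respect to the scalar product $\Tr XY$.

\begin{lemma}\label{l:osc}
For $k=1,2$, let $\Theta_k$ and $\A_k$ be regular at $x_k$ with bounds $B\ge1$ and $1$ respectively, and let $\Theta_k$ be real on real matrices. Put $\Theta=\Theta_1+\Theta_2$ and $\A=\A_1\A_2$. Suppose that for some $\beta\in(0,1]$
\begin{equation}\label{cond}
\|\nabla\Theta(0)\|_{\HS}\ge\beta nB,\qquad BL\le n^{1-\epsilon},\qquad\beta^4L\min\{1,B^2/n\}\ge n^\epsilon .
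\end{equation}
Then $\E'\A(\Delta)e^{i\Theta(\Delta)}$ is negligible for $\Delta=\Delta_+$, $\Delta_-$ and $\Delta_++\Delta_-$.
\end{lemma}

\textit{Proof.} Let $Y_k=\nabla\Theta_k(0)$ and $Y=Y_1+Y_2$. By Cauchy's estimate, $Y_k=\G_{x_k}^{1/2}Z_k\G_{x_k}^{1/2}$ with $\|Z_k\|_{\HS}\prec B$. So the entries of $Y_k$, and the norms of the columns of $(M-x_k)Y_k$, are $\prec B$. By (\ref{cond}), the number of columns of $Y$ with norm at least $\beta B\sqrt n/2$ is therefore $\succ\beta^2n$.

Take such a column $j$. Put $\theta_{ij}=2Y_{ij}/\sqrt n$ and $m=\lceil\sqrt n/(\beta B)\rceil$. Since $mB/\sqrt n\le n^{1/4}+n^{1/2-\epsilon}$, Lemma \ref{l:net} applies to the $j$th columns of $2mY_k/\sqrt n$. By subadditivity, $d_{ij}(\theta_{ij})\ge n^{-\epsilon/8}/m$ for all but $n/10$ indices $i\ne j$. At least $n/4$ of these edges lie in each of $\mathcal E_+$ and $\mathcal E_-$. Hence
\[
\frac L{n^2}\sum_{e\in\mathcal E_\pm}\big(1-|\phi_e(\theta_e)|\big)\succ L\beta^2m^{-2}n^{-\epsilon/4}\ge n^{3\epsilon/4}/4 .
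\]
The edge $e$ contributes to $\E'e^{i\Tr Y\Delta}$ a factor of modulus at most $1-Ln^{-2}(1-|\phi_e(\theta_e)|)$. We can thus split the edges into $H=\lfloor n^{\epsilon/10}\rfloor$ groups and write $\Delta=\E'\Delta+\sum_{l=1}^H\Delta_l$, with independent centred $\Delta_l$ such that $|\E'e^{i\Tr Y\Delta_l}|\le1/n$. Condition each $\Delta_l$ on (\ref{small}) for $x=x_1,x_2$. This has a negligible cost, preserves independence, and replaces $1/n$ by $2/n$.

Put $\rho(\Delta)=\Theta(\Delta)-\Theta(0)-\Tr Y\Delta$ and
\[
g(z_1,\dots,z_H)=(\A e^{i\rho})\Big(\E'\Delta+\sum_lz_l\Delta_l\Big).
\]
On the polydisc $|z_l|\le4$ we have $|\rho|\prec Bn^{2\epsilon/5}L/n\le n^{-\epsilon/2}$, so $|g|\le2$. Write
\[
g(1,\dots,1)=\sum_{J\subset\{1,\dots,H\}}g_J,\qquad
g_J=\int_{[0,1]^J}\Big(\prod_{l\in J}\partial_{z_l}\Big)g\,\Big|_{z_l=0,\ l\notin J}\,dz_J .
\]
The term $g_J$ depends only on the $\Delta_l$ with $l\in J$, and $|g_J|\le2\cdot3^{-|J|}$. Integrating the other blocks first, we bound the expectation by
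\[
2\sum_J3^{-|J|}(2/n)^{H-|J|}=2(1/3+2/n)^H .\qquad\square
\]

Every interval $[k/n,(k+1)/n]$ contains $\prec1$ eigenvalues of $M$, so we can choose in it a point at distance $\succ1/n$ from the spectrum. These points divide the line into intervals. We call the intervals that contain eigenvalues \emph{clusters}. A cluster is \emph{lonely} if fewer than $3n^\epsilon$ eigenvalues lie within $n^{-1+10\epsilon}$ of its midpoint. Covering $[-5,5]$ by intervals of length $n^{-1+10\epsilon}/2$, we see that the lonely clusters contain at most $Cn^{1-9\epsilon}$ eigenvalues in all. Let $f_I[\varphi]$ be the sum of $\varphi$ over the eigenvalues of $M'$ in the cluster $I$. Put
\[
t_0=n^{1+4\epsilon},\qquad t_1=n^{2-4\epsilon},\qquad t_2=n^{2+5\epsilon}.
\]

\begin{lemma}\label{l:cluster}
Outside an event of negligible probability, $M$ and $M'$ have the same number of eigenvalues in each cluster. Let $\widehat\varphi$ be supported in $\{t/2\le|\tau|\le2t\}$, let $\|\widehat\varphi\|_{L^1}\le1$, and let $I\ne J$ be clusters. Then $\E'f_I[\varphi]$ and $\E'f_I[\varphi]f_J[\varphi]$ are negligible in each of the following cases:
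\begin{itemize}
\item[(a)] $t_0/2\le t\le2t_1$ and $L=n^{2-2\epsilon}/t$;
\item[(b)] $t_1/2\le t\le2t_2$, $L=n^{1/5}$, and $I$ is not lonely.
\end{itemize}
\end{lemma}

\textit{Proof.} Let $I$ have midpoint $x$ and contain $r\prec1$ eigenvalues, and let $U$ be the $n\times r$ matrix of their eigenvectors. On the circle with diameter $I$ we have $\|\G_x^{-1}G(z)\|\prec1$. For $\|\Delta\|_x\le(\log n)^{-C}$, the Neumann series gives there
\[
(M+\Delta-z)^{-1}=G(z)+\G_x^{1/2}Z\G_x^{1/2},\qquad\|Z\|\prec\|\Delta\|_x .
\]
So the Riesz projection $P=P(\Delta)$ associated with the circle is holomorphic and has rank $r$. This proves the first assertion. The circle has length $O(1/n)$ and $\|\G_x\|\le n$, so $\Sigma=U^TPU$ satisfies $\|\Sigma-1\|\prec\|\Delta\|_x$. Hence the symmetric matrix
\[
h_I(\Delta)=\Sigma^{-1/2}U^T(M+\Delta-x)PU\Sigma^{-1/2}
\]
is regular at $x$ with bound $\prec1/n$. Its differential at $0$ is $\Delta\mapsto U^T\Delta U$. For real $\Delta$, the eigenvalues of $x+h_I(\Delta)$ are those of $M+\Delta$ in $I$.

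For a real symmetric $r\times r$ matrix $h$ put $\chi(z)=\det(z-h)$. The divided difference of $e^{i\tau z}\chi'(z)$ at the eigenvalues of $h$ equals $\Tr e^{i\tau h}$. Let $v$ be uniform on the unit sphere of $\mathbb C^r$, so that $(|v_a|^2)_{a\le r}$ is uniform on the simplex. The Hermite--Genocchi formula gives
\[
\Tr e^{i\tau h}=\frac1{(r-1)!}\,\E_v\,\frac{d^{r-1}}{dz^{r-1}}\big(e^{i\tau z}\chi'(z)\big)\Big|_{z=v^*hv}.
\]
The integrand is $e^{i\tau v^*hv}$ times a polynomial in $h$. For complex $h$ with $\|h\|\le1$ and $|\tau|\le n^3$, this polynomial is bounded by $n^{Cr}$. Such a factor does not affect negligibility.

By Fourier inversion, it therefore suffices to prove that $\E'\A e^{i\Theta}$, evaluated at $\Delta_++\Delta_-$, is negligible. Here $\A$ is as in Lemma \ref{l:osc},
\[
\Theta=\tau\,v^*h_Iv+\tau'\,v'^*h_Jv',\qquad t/2\le|\tau|\le2t,\quad|\tau'|\le2t,
\]
and $v,v'$ are unit vectors. The case of a single cluster corresponds to $\tau'=0$. Both terms of $\Theta$ are regular with bound $\prec T$, where $T=t/n$.

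(a) The gradient of the first term at $0$ is $\tau U\Re(vv^*)U^T$. It has rank at most $2$ and trace $\tau$, and it is orthogonal to the gradient of the second term. So $\|\nabla\Theta(0)\|_{\HS}\ge t/4$. Moreover $TL=n^{1-2\epsilon}$ and $L\min\{1,T^2/n\}\ge n^{2\epsilon}/2$. Thus Lemma \ref{l:osc} applies with $B=T(\log n)^C$ and $\beta\succ1$.

(b) Now the quadratic part of $\Theta$ is not small. Let $\widetilde\Delta_+$ be an independent copy of $\Delta_+$. By the Schwarz inequality,
\[
|\E'\A e^{i\Theta}|^2\le\E'\,\A(\Delta_++\Delta_-)\,\overline{\A(\widetilde\Delta_++\Delta_-)}\,e^{i\Theta^\#(\Delta_-)},
\]
where $\Theta^\#(\Delta)=\Theta(\Delta_++\Delta)-\Theta(\widetilde\Delta_++\Delta)$. Fix $\Delta_+$ and $\widetilde\Delta_+$. The conjugated factor extends holomorphically in $\Delta_-$ by reflection. By (\ref{small}), the two terms of $\Theta^\#$ are regular with bound $B=n^\epsilon T\sqrt{L/n}$, and $n^{1/2}\le B\le n^{7/10}$. Lemma \ref{l:osc} applies to $\Delta_-$, with $\beta=n^{-24\epsilon}$, as soon as $Y^\#=\nabla\Theta(\Delta_+)-\nabla\Theta(\widetilde\Delta_+)$ satisfies
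\begin{equation}\label{Ybig}
\|Y^\#\|_{\HS}\ge Tn/B_0,\qquad B_0=n^{23\epsilon}\sqrt{n/L}.
\end{equation}
It remains to show that (\ref{Ybig}) fails only with negligible probability.

Let $u_l$ be the eigenvectors of $M$. Choose an eigenvalue $\lambda_a\in I$ whose coordinate in $v$ satisfies $|v_a|^2\ge1/r$. Since $I$ is not lonely, there are $R=\lfloor n^\epsilon\rfloor$ eigenvalues $\lambda_l\notin I\cup J$ that lie on one side of $I$, within $2n^{-1+10\epsilon}$ of $\lambda_a$. For $s\in\R^R$ put
\[
A_s=\sum_ls_l(u_au_l^T+u_lu_a^T),\qquad\Theta_s(\Delta)=\Tr A_s\nabla\Theta(\Delta).
\]
Since $\|A_s\|_y\le\sqrt2\,n|s|$ for every $y$, the two terms of $\Theta_s$ are regular with bound $\prec Tn|s|$. A perturbation in the direction $A_s$ leaves $h_J$ unchanged, and in $h_I$ it changes only the diagonal entry with index $a$. Second order perturbation theory gives
\[
|\Tr A_s\nabla\Theta_s(0)|=2|\tau||v_a|^2\sum_l\frac{s_l^2}{|\lambda_a-\lambda_l|},
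\]
because all the differences $\lambda_a-\lambda_l$ have the same sign. Hence $\|\nabla\Theta_s(0)\|_{\HS}\succ n^{1-10\epsilon}\cdot Tn|s|$. If $B_0/2\le Tn|s|\le2B_0$, then (\ref{cond}) holds for $\Theta_s$, with bound $B_0(\log n)^C$ and $\beta\succ n^{-10\epsilon}$. So $\E'e^{i\Theta_s(\Delta_+)}$ is negligible.

Let the $s_l$ be independent centred Gaussian variables of variance $\varsigma^2$, where $\varsigma=B_0/(Tn\sqrt R)$. Then $|s|$ lies in the required range outside an event of negligible probability. Consequently
\[
\E'\exp\big(-\varsigma^2\|Y^\#\|_{\HS}^2\big)\le\E'\E_se^{i\Tr A_sY^\#}=\E_s|\E'e^{i\Theta_s(\Delta_+)}|^2
\]
is negligible. Thus $\|Y^\#\|_{\HS}\ge1/\varsigma$ outside an event of negligible probability, which gives (\ref{Ybig}). $\square$

\medskip
\textit{Proof of Proposition \ref{p:high}.} Normalize $t\|\varphi\|_{L^2}^2=1$. Then $\|\widehat\varphi\|_{L^1}\le C$, and by the Plancherel--P\'olya inequality
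\begin{equation}\label{PP}
\sum_{k\in\mathbb Z}\ \sup_{[k/t,(k+1)/t]}\varphi^2\le C .
\end{equation}
In particular $|\N_n[\varphi]|\le Cn$. So we may ignore the complement of $\Omega$ and all events of negligible probability.

We first bound the expected number of eigenvalues in short intervals. Fix a Schwartz function $k\ge\mathbf 1_{[-1,1]}$ with $\widehat k$ supported in $[-1,1]$, and let $t_0\le s\le t_1$. Split $k(s(\cdot-x))$ into a part with frequencies $O(t_0)$ and $O(\log n)$ dyadic parts. The first part is bounded by $C(t_0/s)(1+t_0|\cdot-x|)^{-2}$, so its trace is $\prec t_0/s$ on $\Omega$. The other parts have negligible expected traces, by Lemma \ref{l:cluster}(a) and because $M'$ has the law of $M$. Hence, uniformly in $x$,
\begin{equation}\label{weg1}
\E\#\{j:|\lambda_j-x|\le1/s\}\prec t_0/s,\qquad t_0\le s\le t_1 .
\end{equation}
Next take $L=n^{1/5}$. Let $\Lambda'$ be the set of eigenvalues of $M'$, with multiplicities, that lie in non-lonely clusters of $M$. Split $k(t_2(\cdot-x))$ in the same way at frequency $t_1$. Using (\ref{weg1}) for the low part and Lemma \ref{l:cluster}(b) for the others, we get
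\begin{equation}\label{weg2}
\E\#\{\lambda\in\Lambda':|\lambda-x|\le1/t_2\}\prec t_0/t_2 .
\end{equation}

Suppose that $t\le t_1$. By Lemma \ref{l:cluster}(a), the cross terms in $\E(\sum_If_I[\varphi])^2$ are negligible. Each cluster contains $\prec1$ eigenvalues, so (\ref{PP}) and (\ref{weg1}) give
\[
\sum_I\E f_I[\varphi]^2\prec\E\sum_j\varphi(\lambda_j)^2\prec t_0/t\le n^{-\epsilon}.
\]

Suppose that $t>t_1$, and take $L=n^{1/5}$. Now (\ref{PP}) and (\ref{weg1}) give $\E\sum_j\varphi(\lambda_j)^2\prec t_0/t_1=n^{-1+8\epsilon}$. By the Schwarz inequality, the contribution of the lonely clusters has second moment $\prec n^{1-9\epsilon}n^{-1+8\epsilon}=n^{-\epsilon}$. If $t\le t_2$, the contribution of the other clusters has second moment $\prec n^{-1+8\epsilon}$, by Lemma \ref{l:cluster}(b). If $t>t_2$, then by (\ref{PP}) and (\ref{weg2}) this second moment is at most
\[
n\,\E\sum_{\lambda\in\Lambda'}\varphi(\lambda)^2\prec nt_0/t_2=n^{-\epsilon}.\qquad\square
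\]

\textit{Proof of Theorem \ref{t:1}.} We first prove (\ref{main}). Let $\|\varphi\|_{H^{1/2}}+\|\varphi\|_{C^\alpha}=1$ and $\epsilon=\delta/6$. Take a Littlewood--Paley decomposition $\varphi=\sum_{j\ge0}\varphi_j$ in which $\widehat\varphi_0$ is supported in $|\tau|\le2n$, and $\widehat\varphi_j$ in $2^{j-1}n\le|\tau|\le2^{j+1}n$ for $j\ge1$. For $j\ge1$,
\[
\|\varphi_j\|_\infty\le C(2^jn)^{-\alpha},\qquad\|\varphi_j\|_{C^{\alpha/2}}\le C(2^jn)^{-\alpha/2},\qquad2^jn\|\varphi_j\|_{L^2}^2\le C .
\]
Thus $[\varphi_j]_{\alpha/2}\le C2^{-j\alpha/2}$ for all $j\ge0$.

Let $2^j\le n^{5\epsilon}$, and fix an even $p\ge8/\alpha$. The function $F=\N_n^*[\varphi_j]^p$ has type $T=2^{j+1}p\le n^\delta$, with $\|F\|\le(Cn)^p$. Since $\rho_{sc}$ has bounded variation,
\[
F_\xi=\Big(\N_n^*[\varphi_j(\xi_1/n+\sigma\,\cdot)]+O(|\xi|\,\|\varphi_j\|_\infty)\Big)^p .
\]
Proposition \ref{p:goe} gives $(\E_\gamma F_\xi^2)^{1/2}\le C(1+|\xi|)^p2^{-jp\alpha/2}$. Proposition \ref{p:comp} with $K=4p+4$ then yields
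\[
\big(\E\,\N_n^*[\varphi_j]^p\big)^{1/p}\le C2^{2j/p-j\alpha/2}+C/n\le C2^{-j\alpha/4}+C/n .
\]
The sum of these bounds over $2^j\le n^{5\epsilon}$ is $O(1)$.

There are $O(\log n)$ indices with $n^{5\epsilon}<2^j\le n^{2/\alpha}$. For each of them, Proposition \ref{p:high} gives $\E\,\N_n[\varphi_j]^2\prec n^{-\epsilon}$, and integration by parts gives $n|\int\varphi_j\rho_{sc}|\le C2^{-j}$. The sum of all the remaining $\varphi_j$ is $O(n^{-2})$ uniformly. This proves (\ref{main}).

By Lemma \ref{l:trunc}, it suffices to prove the theorem for the truncation of $M$. For polynomials the assertion is the theorem of Bai and Yao \cite{BY}. (The case $w_2=0$ follows from it by adding a small Gaussian diagonal.) By (\ref{norm}), the assertion also holds for a polynomial multiplied by a smooth cutoff equal to $1$ on $[-4,4]$.

Every compactly supported $\varphi\in H^{1/2}\cap C^\alpha$ is a limit of such functions $\varphi^{(k)}$ in $H^{1/2}\cap C^{\alpha/2}$. By (\ref{main}), $\N_n^*[\varphi-\varphi^{(k)}]\to0$ in $L^2$ as $k\to\infty$, uniformly in $n$. Clearly $m[\varphi^{(k)}]\to m[\varphi]$. Also by (\ref{main}), $V[\varphi^{(l)}-\varphi^{(k)}]\to0$ as $k,l\to\infty$. Fatou's lemma for the series (\ref{var}) gives $V[\varphi-\varphi^{(k)}]\to0$, and so $V[\varphi^{(k)}]\to V[\varphi]$. The theorem therefore holds for compactly supported functions in $H^{1/2}\cap C^\alpha$.

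Finally, let $\varphi$ be as in the statement, with $\alpha<1$. Since $4-xy\ge\sqrt{4-x^2}\sqrt{4-y^2}$, the condition $V[\varphi]<\infty$ implies $\varphi\in H^{1/2}(-2,2)$. Reflect $\varphi|_{[-2,2]}$ evenly at $\pm2$ and multiply by a cutoff. This gives a compactly supported $\widetilde\varphi\in H^{1/2}\cap C^\alpha$ which equals $\varphi$ on $[-2,2]$.

The function $(|x|-2)_+^\alpha$, cut off outside $[-4,4]$, also belongs to $H^{1/2}\cap C^\alpha$, and for it $m=V=0$. By the case already proved, $\sum_j(|\lambda_j|-2)_+^\alpha\to0$ in probability. In particular, with probability $1-o(1)$ all eigenvalues lie in the neighbourhood where $\varphi$ is H\"older continuous. There $|\varphi-\widetilde\varphi|\le C(|x|-2)_+^\alpha$. Hence $\N_n^*[\varphi]-\N_n^*[\widetilde\varphi]\to0$ in probability, and the theorem follows. $\square$

\begin{thebibliography}{99}
\small
\bibitem{AW} R. Askey, S. Wainger, Mean convergence of expansions in Laguerre and Hermite series, Amer. J. Math. 87 (1965), 695--708.
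\bibitem{BY} Z. D. Bai, J. Yao, On the convergence of the spectral empirical process of Wigner matrices, Bernoulli 11 (2005), 1059--1092.
\bibitem{BvH} A. S. Bandeira, R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, Ann. Probab. 44 (2016), 2479--2506.
\bibitem{BD} J. Breuer, M. Duits, The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles, Adv. Math. 265 (2014), 441--484.
\bibitem{CMS} C. Cacciapuoti, A. Maltsev, B. Schlein, Bounds for the Stieltjes transform and the density of states of Wigner matrices, Probab. Theory Related Fields 163 (2015), 1--59.
\bibitem{CL} X. Chen, S. Li, Low-degree hardness rules out eigenvalue tests but not eigenvector tests, arXiv:2611.34728.
\bibitem{CTV} K. Costello, T. Tao, V. Vu, Random symmetric matrices are almost surely nonsingular, Duke Math. J. 135 (2006), 395--413.
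\bibitem{FR} P. J. Forrester, E. M. Rains, Inter-relationships between orthogonal, unitary and symplectic matrix ensembles, MSRI Publ. 40 (2001), 171--207; arXiv:solv-int/9907008.
\bibitem{GLZ} E. Gin\'e, R. Lata{\l}a, J. Zinn, Exponential and moment inequalities for $U$-statistics, in High Dimensional Probability II, Birkh\"auser, 2000, 13--38.
\bibitem{GT} F. G\"otze, A. Tikhomirov, The rate of convergence for spectra of GUE and LUE matrix ensembles, Cent. Eur. J. Math. 3 (2005), 666--704.
\bibitem{Ja} S. Janson, Gaussian Hilbert Spaces, Cambridge University Press, 1997.
\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998), 151--204.
\bibitem{KKP} A. Khorunzhy, B. Khoruzhenko, L. Pastur, Asymptotic properties of large random matrices with independent entries, J. Math. Phys. 37 (1996), 5033--5060.
\bibitem{Ko} P. Kopel, Regularity conditions for convergence of linear statistics of GUE, preprint, 2015.
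\bibitem{KMW} D. Kunisky, C. Moore, A. S. Wein, Tensor cumulants for statistical inference on invariant distributions, Proc. FOCS 2024.
\bibitem{KWB} D. Kunisky, A. S. Wein, A. S. Bandeira, Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio, arXiv:1907.11636.
\bibitem{LS} B. Landon, P. Sosoe, Almost-optimal bulk regularity conditions in the CLT for Wigner matrices, arXiv:2204.03419.
\bibitem{LP} A. Lytova, L. Pastur, Central limit theorem for linear eigenvalue statistics of random matrices with independent entries, Ann. Probab. 37 (2009), 1778--1840.
\bibitem{Pi} I. Pinelis, Optimum bounds for the distributions of martingales in Banach spaces, Ann. Probab. 22 (1994), 1679--1706.
\bibitem{RV} M. Rudelson, R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, Adv. Math. 218 (2008), 600--633.
\bibitem{Sh} M. Shcherbina, Central limit theorem for linear eigenvalue statistics of the Wigner and sample covariance random matrices, J. Math. Phys. Anal. Geom. 7 (2011), 176--192.
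\bibitem{SW} P. Sosoe, P. Wong, Regularity conditions in the CLT for linear eigenvalue statistics of Wigner matrices, Adv. Math. 249 (2013), 37--87.
\bibitem{TW} C. A. Tracy, H. Widom, On orthogonal and symplectic matrix ensembles, Comm. Math. Phys. 177 (1996), 727--754.
\bibitem{Ve} R. Vershynin, Invertibility of symmetric random matrices, Random Structures Algorithms 44 (2014), 135--182.
\bibitem{Zh} A. Zhang, Almost-optimal CLT for G$\beta$E via Lorentzian polynomials, arXiv:2610.24211.
\end{thebibliography}

\end{document}
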